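# Expanding sound waves: global solutions of the compressible Euler equations without symmetry in two and three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence for an open set of small irrotational perturbations of a non-vacuum rest state of the compressible Euler equations, in two and three spatial dimensions. No symmetry is assumed, and the equation of state is genuinely nonlinear, so the null condition fails. The open set is defined by an explicit sign condition on the radiation field of the linearized flow. Our solutions decay faster than linear waves, according to a law that is independent of the data: the supremum of $|\operatorname{div}v|$ is asymptotic to $(2|\kappa|t)^{-1}$ in two dimensions and to $(|\kappa|t\log t)^{-1}$ in three, where $\kappa$ is the nonlinearity coefficient. The term that normally causes shocks is the source of this decay. In two dimensions it is too strong to be treated perturbatively, and we use its sign at every order of differentiation.

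**Keywords:** compressible Euler equations; global existence; null structure; radiation field; rarefaction; vectorfield method

## 1. Introduction

This article concerns barotropic fluids on $\mathbb R^{1+d}$, $d\in\{2,3\}$, near a state of rest with positive density. Small sound waves in such fluids are expected to steepen into shocks. For compactly supported irrotational data in three dimensions, this is now a theorem. We identify an open set of small irrotational data for which no shock ever forms.

### 1.1. Basic background

With $B:=\partial_t+v\cdot\nabla$, the equations are
$$B\rho=-\rho\operatorname{div}v,\qquad Bv=-\rho^{-1}\nabla p(\rho).\tag{1.1}$$
We assume that $p$ is smooth and that the sound speed $c:=\sqrt{p'}$ is positive. We choose units in which the rest state has $\rho=1$ and $c(1)=1$. Our only further assumption on $p$ is genuine nonlinearity:
$$\kappa:=1+c'(1)\neq0.$$
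For a polytropic gas, $\kappa=(\gamma+1)/2$.

For irrotational flow, we write
$$v=\nabla\phi,\qquad h(\rho)=-\partial_t\phi-\tfrac12|\nabla\phi|^2,\qquad h(\rho):=\int_1^\rho\frac{c^2(y)}{y}\,dy.\tag{1.2}$$
Then (1.1) is equivalent to
$$\Box_g\phi:=g^{\alpha\beta}(\partial\phi)\,\partial_\alpha\partial_\beta\phi=0,\qquad g^{-1}=-B\otimes B+c^2\sum_a\partial_a\otimes\partial_a.\tag{1.3}$$
Here $g$ is the acoustical metric. Our $\Box_g$ is the principal part of the covariant wave operator used in [LS1].

### 1.2. Summary of the main results and preliminary discussion

The precise statements are in Section 2.

> **Summary.** Consider small irrotational data decaying slightly more slowly than $|x|^{-(d-1)/2}$. Suppose that the radiation field of $\kappa\operatorname{div}v$ for the linearized flow is positive, with a quantitative lower bound. Then the solution is smooth for all $t\ge0$. This condition is open and is satisfied by data arbitrarily close to rest. In three dimensions, it yields an open set of solutions that are smooth on the entire spacetime.

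Most of the multidimensional theory points in the opposite direction. Sideris [Si] and Rammaha [R] proved breakdown for classes of small data. Alinhac [A1, A2], Christodoulou [C] and Christodoulou–Miao [CM] described the singularity. Luk and Speck [LS1] showed that the geometric structure behind these results survives in the presence of vorticity, and used it to prove shock formation in [LS2, LS3]. Recently, Klainerman, Wang, Yang and Yu [KWYY] proved that in three dimensions every nontrivial, small, compactly supported, irrotational perturbation of a polytropic gas forms a shock.

Global smooth solutions are known when the null condition holds, which requires $\kappa=0$ (see [A3, H]). They are also known for gases that spread out to vacuum [G, Se]. For $\kappa\ne0$ and positive limiting density, the closest results known to us are the following, all for $d=3$.

- D. Yu [Y] constructed future-global solutions by integrating backwards from prescribed asymptotic data.
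- Q. Wang [Wa] proved global existence without symmetry in an exterior region, under an expansion condition on the data.
- Abbrescia, Speck and Yu [ASY] proved global existence in the entire spacetime for a class of small spherically symmetric solutions.

The idea that rarefaction can prevent shocks is present in these works. Our theorem treats the Cauchy problem on all of space, without symmetry. For $d=2$ we know of no earlier result of this kind.

### 1.3. Preliminary overview of the proof

1. **(The Riccati term)** Following the viewpoint of [LS1], we single out the interaction involving two derivatives transversal to the outgoing sound cones. In shock formation, it drives the inverse foliation density $\mu$ to zero. For our data, it drives $\mu$ to infinity. All other interactions contain a tangential derivative.

2. **(Three dimensions)** Here the Riccati term is critical. We adapt the method of Lindblad [L] (see also [A4]), combining slowly growing energies with sharp decay along characteristics. The slow spatial decay of the data provides a margin of positivity that dominates the errors on every characteristic.

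3. **(Two dimensions)** Here the Riccati term is supercritical, and even the expected decay rate $1/t$ comes with a constant that is not small. We first deform the linear solution by a contact transformation, in the spirit of Whitham's nonlinearization rule [Wh]. We then estimate the remainder with energies in which each derivative carries a weight proportional to $\mu$. The growth of this weight is cancelled by the Riccati terms in the commuted equations. Tangential derivatives are controlled by Alinhac's ghost weight [A3].

### 1.4. Paper outline

Section 2 states the theorems. Section 3 contains the null decompositions and the linear theory. Sections 4 and 5 treat $d=3$ and $d=2$, respectively.

## 2. Statement of the main theorems

### 2.1. Notation

We set
$$r=|x|,\quad\theta=x/r,\quad s=r-t,\quad R=1+2t+r,\quad\langle y\rangle=(1+|y|^2)^{1/2}.$$
The symbol $\partial$ denotes the spacetime gradient. We write $L=\partial_t+\partial_r$, and $\bar\partial=(L,\nabla-\theta\partial_r)$ for the tangential derivatives.

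The letter $Z$ denotes a translation, a rotation, a boost $t\partial_i+x^i\partial_t$, or the scaling field $t\partial_t+r\partial_r$. A product of $|I|$ such fields is written $Z^I$, and $|Z^{\le k}f|:=\sum_{|I|\le k}|Z^If|$.

### 2.2. Preliminary ingredients

Let $\eta>0$ be small and put $m:=\frac{d-1}2-\eta$. We consider smooth data
$$(\rho,v)|_{t=0}=(1+\varepsilon\rho_0,\ \varepsilon v_0),\qquad\operatorname{curl}v_0=0,\tag{2.1}$$
with finite norm
$$\|(\rho_0,v_0)\|:=\sum_{k\le N}\sup_x\,\langle x\rangle^{m+k}|\nabla^k(\rho_0,v_0)|.$$
The number of derivatives used in the proofs is bounded by an absolute constant. We fix $N$ large enough to accommodate them.

**Definition 2.1 (Expansion profile).** Let $(\rho_1,v_1)$ solve
$$\partial_t\rho_1+\operatorname{div}v_1=0,\qquad\partial_tv_1+\nabla\rho_1=0$$
with data $(\rho_0,v_0)$. The *expansion profile* of the data is
$$G(s,\theta):=\lim_{t\to\infty}t^{(d-1)/2}\operatorname{div}v_1\big(t,(t+s)\theta\big).$$

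By Lemma 3.2, the limit exists and
$$|G(s,\theta)|\le C\|(\rho_0,v_0)\|\,\langle s\rangle^{-1+\eta}.\tag{2.2}$$

### 2.3. Statement of the main result I: Global existence

Set $\tau(t)=t^{1/2}$ if $d=2$, and $\tau(t)=\log\langle t\rangle$ if $d=3$.

**Theorem 2.2 (Global existence and universal decay).** *There is an absolute constant $\eta_0>0$ with the following property. Let $d\in\{2,3\}$, $0<\eta\le\eta_0$ and $A,c_0>0$. Then there are $\varepsilon_0,C>0$ such that if $0<\varepsilon<\varepsilon_0$, $\|(\rho_0,v_0)\|\le A$ and*
$$\kappa\,G(s,\theta)\ge c_0\langle s\rangle^{-1+\eta}\qquad\text{for all }(s,\theta),\tag{2.3}$$
*then (1.1), (2.1) has a smooth solution on $[0,\infty)\times\mathbb R^d$. It satisfies*
$$\|(\rho-1,v)(t)\|_{L^\infty}\le C\varepsilon\langle t\rangle^{-\frac{d-1}2+\frac1{10}},\qquad\|\partial(\rho,v)(t)\|_{L^\infty}\le\frac{C\varepsilon\langle t\rangle^{-\frac{d-1}2}}{1+\varepsilon\tau(t)}.\tag{2.4}$$
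*Moreover,*
$$\lim_{t\to\infty}t\,\|\operatorname{div}v\|_{L^\infty}=\frac1{2|\kappa|}\quad(d=2),\qquad\lim_{t\to\infty}t\log t\,\|\operatorname{div}v\|_{L^\infty}=\frac1{|\kappa|}\quad(d=3).\tag{2.5}$$

**Corollary 2.3 (Open sets of global solutions).** *Let $0<\eta\le\eta_0$. In the space of smooth irrotational data with the norm $\|\cdot\|$, the rest state lies in the closure of an open set of data whose solutions are smooth for all $t\ge0$.*

*There is also a fixed pair $(\rho_*,v_*)$ with the following property. For every irrotational $(\rho_0,v_0)$ of finite norm, the pair $(\rho_0,v_0)+M(\rho_*,v_*)$ satisfies (2.3) when $M$ is large.*

*If $d=3$, one can take $(\rho_*,v_*)=(\kappa\langle x\rangle^{-1+\eta},0)$, and the corresponding solutions are smooth for all $t\in\mathbb R$.*

### 2.4. Statement of the main result II: The role of the sign

**Theorem 2.4 (Necessity of the sign in three dimensions).** *Let $d=3$ and $0<\eta\le\eta_0$. Let $(\rho_0,v_0)$ be irrotational with finite norm, and suppose that $\kappa G<0$ at some point. For small $\varepsilon$, there is no smooth solution of (1.1), (2.1) on $[0,\infty)\times\mathbb R^3$ with*
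$$\langle t\rangle\|\partial(\rho,v)(t)\|_{L^\infty}\le\varepsilon^{2/3}\qquad\text{for all }t\ge0.$$

**Remark 2.5 (Scope).** Our data are irrotational and have infinite energy. By [KWYY], some tail at spatial infinity is unavoidable when $d=3$. We have not optimized $\eta_0$. Theorem 2.4 excludes the decay (2.4), but does not assert that a shock forms.

## 3. Null decompositions and the linear flow

From now on, implicit constants may depend on $p,\eta,A,c_0$. They do not depend on $\varepsilon$ or on the time of existence.

### 3.1. Standard facts

We use the following facts from the vectorfield method [K; H, Chapter VI]. The commutator $[Z,\partial]$ is a constant linear combination of translations. With $\Box=-\partial_t^2+\Delta$, the commutator $[Z,\Box]$ is a constant multiple of $\Box$. Both vanish if $Z$ is a translation. In addition,
$$|\bar\partial f|\lesssim R^{-1}|Z^{\le1}f|,\qquad\langle s\rangle^j|\partial^jf|\lesssim|Z^{\le j}f|.\tag{3.1}$$
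For $d=3$, the Klainerman–Sobolev inequality states that
$$|f(t,x)|\lesssim R^{-1}\langle s\rangle^{-1/2}\,\big\||Z^{\le2}f|(t)\big\|_{L^2}.\tag{3.2}$$

We call $\{t\ge2,\ |s|\le t/2\}$ the *wave zone*. There, the fields $Z$ on the one hand, and $tL$, $\langle s\rangle\partial_r$ and the rotations on the other, are linear combinations of each other. The coefficients and all their $Z$-derivatives are bounded.

### 3.2. The null structure of the equation

Let $n=(-1,\theta)$ be the differential of $s$. Then
$$\partial_\alpha f=n_\alpha\partial_rf+O(|\bar\partial f|),\qquad\partial_\alpha\partial_\beta f=n_\alpha n_\beta\partial_r^2f+O(|\bar\partial\partial f|).\tag{3.3}$$
Write $\Box_g=\Box+H^{\alpha\beta}\partial_\alpha\partial_\beta$, where
$$H^{\alpha\beta}=H^{\alpha\beta}(\partial\phi)=H_0^{\alpha\beta\gamma}\partial_\gamma\phi+O(|\partial\phi|^2).$$
By (1.2), $c^2=1-2(\kappa-1)\partial_t\phi+O(|\partial\phi|^2)$. Hence (1.3) gives
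$$V(\partial\phi):=\tfrac12H^{\alpha\beta}n_\alpha n_\beta=\kappa\partial_r\phi-(\kappa-1)L\phi+O(|\partial\phi|^2),\qquad H_0^{\alpha\beta\gamma}n_\alpha n_\beta n_\gamma=2\kappa.\tag{3.4}$$
We put $\mathcal L:=L+V\partial_r$.

**Lemma 3.1 (Transport form of the wave operator).** *In the wave zone,*
$$2\mathcal L\big(t^{\frac{d-1}2}\partial_r\psi\big)=t^{\frac{d-1}2}\Big\{\Box_g\psi+O\big(t^{-2}|Z^{\le2}\psi|+t^{-1}|H|\,|\partial Z^{\le1}\psi|\big)\Big\}.\tag{3.5}$$

*Proof.* We have
$$\Box=-L^2+2L\partial_r+\tfrac{d-1}r\partial_r+r^{-2}\Delta_\theta.\tag{3.6}$$
The terms $L^2\psi$, $r^{-2}\Delta_\theta\psi$ and $(r^{-1}-t^{-1})\partial_r\psi$ are $O(t^{-2}|Z^{\le2}\psi|)$. Apply (3.3) and (3.1) to $H^{\alpha\beta}\partial_\alpha\partial_\beta\psi$. ∎

We also use the energy current
$$J^\alpha[\psi]=-g^{\alpha\beta}\partial_\beta\psi\,\partial_t\psi+\tfrac12\delta^\alpha_0\,g^{\beta\gamma}\partial_\beta\psi\,\partial_\gamma\psi.$$
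For small $H$, we have $J^0\approx|\partial\psi|^2$ and $|\theta_iJ^i|\le2J^0$. Its divergence is
$$\partial_\alpha J^\alpha=-\partial_t\psi\,\Box_g\psi-(\partial_\alpha g^{\alpha\beta})\partial_\beta\psi\,\partial_t\psi+\tfrac12(\partial_tg^{\alpha\beta})\partial_\alpha\psi\,\partial_\beta\psi.\tag{3.7}$$

### 3.3. The linear flow

**Lemma 3.2 (Linear estimates).** *Let $\Box\phi_L=0$, with $(-\partial_t\phi_L,\nabla\phi_L)|_{t=0}=\varepsilon(\rho_0,v_0)$ and $\phi_L(0,0)=0$. If $\|(\rho_0,v_0)\|\le A$, then*
$$|Z^I\phi_L|\lesssim\varepsilon R^{1-m},\qquad|\partial Z^I\phi_L|\lesssim\varepsilon R^{-m},\qquad|\partial^2Z^I\phi_L|\lesssim\varepsilon R^{-\frac{d-1}2}\langle s\rangle^{-1+\eta}.\tag{3.8}$$
*The profile $G$ exists and satisfies (2.2). In the wave zone,*
$$t^{\frac{d-1}2}\partial_r^2\phi_L=\varepsilon G(s,\theta)+O(\varepsilon t^{-1+\eta}).\tag{3.9}$$

*Proof.* Each component $\psi$ of $\partial Z^I\phi_L$ is a free wave. At $t=0$, it satisfies $|\psi|+\langle x\rangle|\partial\psi|\lesssim\varepsilon\langle x\rangle^{-m}$. The formulas of Poisson and Kirchhoff give
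$$|\psi(t,x)|\lesssim\varepsilon\int\big(\langle x+ty\rangle^{-m}+t\langle x+ty\rangle^{-m-1}\big)\,d\varpi(y).$$
Here $\varpi$ is a probability measure on the closed unit ball, and it gives mass $O(\varrho^{(d+1)/2})$ to balls of radius $\varrho$. Since $m+1<(d+1)/2$, the integral is $O(t^{-m})$. If $r\ge2t$ or $t\le1$, it is $O(\langle r\rangle^{-m})$. This proves the second bound in (3.8). The first follows by integration from the origin.

Outside the wave zone, $\langle s\rangle\approx R$, and the third bound follows from (3.1). Inside it, (3.5) with $H=0$ gives
$$\big|L\big(t^{\frac{d-1}2}\partial_r\psi\big)\big|\lesssim\varepsilon t^{-2+\eta}.$$
Integrate from $t=\max(2,2|s|)$, and use $|\bar\partial\psi|\lesssim\varepsilon t^{-1-m}$. This gives the third bound. Integrating to $t=\infty$ gives the remaining claims, because $\Delta\phi_L=\partial_r^2\phi_L+O(\varepsilon t^{-1-m})$. ∎

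**Lemma 3.3 (Examples).** *For $d=2$ and $d=3$, there are irrotational data $(\rho_*,v_*)$ of finite norm that satisfy (2.3) for some $c_0>0$.*

*Proof.* For $d=3$, take $(\rho_*,v_*)=(\kappa\langle x\rangle^{-1+\eta},0)$. With $F(s)=\kappa s\langle s\rangle^{-1+\eta}$, the linear solution has
$$\rho_1=\frac{F(r-t)+F(r+t)}{2r}.$$
Hence $G=F'/2=\frac\kappa2(1+\eta s^2)\langle s\rangle^{-3+\eta}$.

For $d=2$, take the data of
$$(\rho_1,v_1)=\operatorname{Re}\Big[\kappa e^{-i\pi/4}\int_{\mathbb R^2}e^{i(x\cdot\xi-t|\xi|)}\,(1,\xi/|\xi|)\,|\xi|^{-\frac32-\eta}e^{-|\xi|}\,d\xi\Big].$$
A dyadic decomposition in $\xi$ shows that their norm is finite. In terms of the Bessel function $J_0$,
$$\operatorname{div}v_1=\operatorname{Re}\Big[2\pi\kappa e^{i\pi/4}\int_0^\infty k^{\frac12-\eta}e^{-k-ikt}J_0(kr)\,dk\Big].$$
Using $J_0(z)=\sqrt{2/(\pi z)}\cos(z-\pi/4)+O(z^{-1})$, we find
$$G=\sqrt{2\pi}\,\kappa\,\Gamma(1-\eta)\operatorname{Re}(1-is)^{-1+\eta}.$$
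Finally, $\operatorname{Re}(1-is)^{-1+\eta}\ge\sin(\pi\eta/2)\langle s\rangle^{-1+\eta}$. ∎

*Proof of Corollary 2.3, assuming Theorem 2.2.* The profile depends linearly on the data. By (2.2), the conditions $\|(\rho_0,v_0)\|<A$ and $\inf\langle s\rangle^{1-\eta}\kappa G>c_0$ are therefore open. For suitable $A$ and $c_0$, they hold for the data of Lemma 3.3. The claim about large $M$ also follows from (2.2). For $d=3$, apply the same argument to the time-reversed data $(\rho_0,-v_0)$, using $v_*=0$. ∎

### 3.4. Setting up the nonlinear problem

Let $\phi$ be the potential of the solution, normalized by $\phi(0,0)=0$. **From now on, $\phi_L$ is the free wave with the same Cauchy data as $\phi$.**

By (1.2), this amounts to changing $\rho_0$ by $O(\varepsilon)$ in norm. By (2.2), the hypotheses of both theorems persist for small $\varepsilon$, after doubling $A$ and halving $c_0$. We keep the letter $G$ for the new profile.

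The equation gives
$$|\partial Z^I(\phi-\phi_L)|\lesssim\varepsilon^2\langle x\rangle^{-2m}\qquad\text{at }t=0.\tag{3.10}$$
To control the far field, rescale a distant ball $\{|x-x_0|\le|x_0|/2\}$ to unit size. The rescaled data have size $O(\varepsilon|x_0|^{-m})$. Standard local existence and finite speed of propagation then show that, on bounded time intervals,
$$\partial Z^I(\phi-\phi_L)=O(r^{-2m}),\qquad Z^I(\phi-\phi_L)=O(r^{1-2m})\qquad\text{as }r\to\infty.$$
Thus the norms used below are finite and continuous in time.

By the standard continuation criterion for (1.3), the solution remains smooth as long as $\partial\phi$ is small and $\partial^2\phi$ is bounded. It therefore suffices to prove a priori estimates.

## 4. The proof in three dimensions

Fix $b=10^{-3}$, assume $\eta\le2^{-10}b$, and put $w=\phi-\phi_L$. Give each translation weight $1$ and each other field $Z$ weight $2$. The weight $\operatorname{wt}I$ of $Z^I$ is the sum of the weights of its factors. Set
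$$a_k:=\sum_{\operatorname{wt}I\le k}|\partial Z^Iw|,\qquad a_{-1}:=0.$$
We make the following bootstrap assumptions on $[0,T)$:
$$\langle t\rangle|\partial^2w|\le\varepsilon^{1/2},\tag{4.1}$$
$$a_{10}\le\varepsilon\langle t\rangle^{-1+b}.\tag{4.2}$$

### 4.1. Estimates that do not use the sign

**Lemma 4.1 (The commuted equation).** *If $\operatorname{wt}I\le k\le20$, then*
$$|\Box_gZ^Iw|\lesssim\frac{\varepsilon^{1/2}}{\langle t\rangle}a_k+\big(\varepsilon\langle t\rangle^{-1+\eta}+a_{\min(k-1,10)}\big)a_{k-1}+\varepsilon^2R^{-2+\eta}\langle s\rangle^{-1+\eta}.\tag{4.3}$$

*Proof.* Apply $Z^I$ to $\Box w=-H^{\alpha\beta}\partial_\alpha\partial_\beta\phi$. The term of highest order is $H\partial^2Z^Iw+H\partial^2Z^I\phi_L$. Its first part belongs to $\Box_gZ^Iw$. Its second part is bounded by the right side of (4.3), by (3.8).

Every other term is a bounded function times
$$\partial Z^{J_1}\phi\cdots\partial Z^{J_l}\phi\cdot\partial^2Z^{J_0}\phi,\qquad l\ge1,\quad\sum_i\operatorname{wt}J_i\le k,\quad\operatorname{wt}J_0\le k-1.$$
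Assign weight $\operatorname{wt}J_0+1$ to the last factor, and substitute $\phi=\phi_L+w$. There are three cases.

- If no factor contains $w$, then (3.8) gives the last term of (4.3).
- If a factor containing $w$ has weight $k$, then it is multiplied by a second derivative of $\phi_L$ or $w$. By (3.8) and (4.1), this gives the first term.
- Otherwise, the $w$-factor of largest weight is bounded by $a_{k-1}$. Any other $w$-factor has weight at most $\min(k-1,\lfloor(k+1)/2\rfloor)$. This gives the second term. ∎

**Lemma 4.2 (Conditional decay).** *Under (4.1) and (4.2),*
$$a_{16}\lesssim\varepsilon^2\langle t\rangle^{1/40}R^{-1}\langle s\rangle^{-1/2},\qquad a_{10}\lesssim\varepsilon^2\langle t\rangle^{-1+b}.\tag{4.4}$$

*Proof.* Let $E_k=\|a_k\|_{L^2}$. By (3.7), (3.10) and (4.3),
$$E_k(t)\lesssim\varepsilon^2+\int_0^t\Big(\varepsilon^{1/2}\langle t'\rangle^{-1}E_k+\varepsilon\langle t'\rangle^{-1+b}E_{k-1}+\varepsilon^2\langle t'\rangle^{-1+\eta}\Big)\,dt'.$$
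Gronwall's inequality and induction give $E_k\lesssim\varepsilon^2\langle t\rangle^{(k+1)b}$ for $k\le20$. Since $21b<1/40$, the first bound in (4.4) follows from (3.2). Integrating it from $r=\infty$ gives, in the wave zone,
$$|Z^Iw|\lesssim\varepsilon^2t^{-\frac12+\frac1{40}}\qquad(\operatorname{wt}I\le16).\tag{4.5}$$

Let $\mathcal R=\{t\ge4,\ |s|\le t^{1/2}\}$ and $M_k(t)=\langle t\rangle\|a_k(t)\|_{L^\infty}$. Outside the interior of $\mathcal R$, the first bound gives $\langle t\rangle a_{16}\lesssim\varepsilon^2$.

From a point of $\mathcal R$, follow the integral curve of $\mathcal L$ backwards until it reaches $\partial\mathcal R$. Apply (3.5) to $\psi=Z^Iw$, where $\operatorname{wt}I\le k\le10$. By (4.4), first bound, and (4.5), the error in (3.5) contributes $O(\varepsilon^2t^{-3/2+1/40})$, which is integrable. Also, $t|\partial\psi|\lesssim t|\partial_r\psi|+|Z^{\le1}\psi|$. Hence (4.3) yields, for $t\ge4$,
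$$M_k(t)\lesssim\varepsilon^2+\int_4^t\Big(\varepsilon^{1/2}M_k+(\varepsilon t'^{\,\eta}+M_{k-1})M_{k-1}+\varepsilon^2t'^{\,\eta}\Big)\frac{dt'}{t'}.$$
For small $\varepsilon$, induction gives $M_k\lesssim\varepsilon^2\langle t\rangle^{2^k\eta}$. Since $2^{10}\eta\le b$, the second bound follows. ∎

The lemma improves (4.2). Together with (3.1), it also gives
$$\langle t\rangle|\partial^2w|\lesssim\varepsilon^2\langle t\rangle^{1/40}\langle s\rangle^{-3/2}.\tag{4.6}$$

### 4.2. The Riccati equation

Set $Y=\kappa t\,\partial_r^2\phi$. Differentiating (1.3), we get
$$\Box_g\partial_i\phi=-(\partial_iH^{\alpha\beta})\partial_\alpha\partial_\beta\phi.$$
We have $|\partial Z^I\phi|\lesssim\varepsilon\langle t\rangle^{-1+b}$ for $\operatorname{wt}I\le10$. By (3.1), (3.3) and (3.4), it follows that
$$\theta^i\Box_g\partial_i\phi=-2\kappa(\partial_r^2\phi)^2+O(\varepsilon^2t^{-3+3b})$$
in the wave zone. Since $\mathcal L\theta=0$, Lemma 3.1 gives
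$$\mathcal LY=-\frac{Y^2}t+e,\qquad|e|\lesssim\varepsilon t^{-2+3b}.\tag{4.7}$$
In the same zone,
$$t|\partial^2\phi|\lesssim|Y|+\varepsilon t^{-1+b},\qquad\kappa t\operatorname{div}v=Y+O(\varepsilon t^{-1+b}).\tag{4.8}$$

Let $\mathcal R_*=\{t\ge\varepsilon^{-1},\ |s|\le t^{1/2}\}$. By (3.8) and (4.6),
$$\langle t\rangle|\partial^2\phi|\lesssim\varepsilon\ \text{ if }t\le\varepsilon^{-1},\qquad\langle t\rangle|\partial^2\phi|\lesssim\varepsilon\langle t\rangle^{-1/3}\ \text{ if }|s|\ge t^{1/2}.\tag{4.9}$$
Every point of $\mathcal R_*$ lies on an integral curve of $\mathcal L$ that enters $\mathcal R_*$ at a point $(t_0,s_0,\theta)$ with $t_0=\max(\varepsilon^{-1},s_0^2)$. By (3.9) and (4.6), the value of $Y$ there is
$$Y_0=\varepsilon\kappa G(s_0,\theta)+O\big(\varepsilon^{5/4}\langle s_0\rangle^{-1}\big).\tag{4.10}$$

### 4.3. Proof of Theorem 2.2 for $d=3$

By (2.2), (2.3) and (4.10),
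$$Y_0\approx\varepsilon\langle s_0\rangle^{-1+\eta}\gtrsim\varepsilon t_0^{-1/2}.$$
The solution of (4.7) with $e=0$ is
$$Y_*=\big(Y_0^{-1}+\log(t/t_0)\big)^{-1}.$$
As long as $Y\ge0$ along the curve, we have
$$\frac d{dt}\frac{|Y-Y_*|}{Y_*}\le\frac{|e|}{Y_*}.$$
Moreover,
$$\int_{t_0}^t\frac{|e|}{Y_*}\,dt'\lesssim t_0^{-\frac12+3b}\le\varepsilon^{1/4}.$$
By continuity, $Y_*/2\le Y\le2Y_*$ along the whole curve.

In particular, $|Y|\lesssim\varepsilon$. By (4.8) and (4.9), $\langle t\rangle|\partial^2\phi|\lesssim\varepsilon$ everywhere. This improves (4.1), so the solution is global.

**Proof of (2.4).** The first estimate follows from (3.8) and (4.4). For the second, we show that $Y\lesssim\varepsilon/(1+\varepsilon\log t)$ in $\mathcal R_*$. If $t_0\le t^{1/2}$, this follows from $Y\le2Y_*$. Otherwise, either $t\le\varepsilon^{-2}$ or $|s_0|\ge t^{1/4}$, and it follows from $Y\le2Y_0$.

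**Proof of (2.5).** Fix $\varepsilon$. Dividing (4.7) by $Y^2$ and integrating gives
$$Y^{-1}=Y_0^{-1}+\log(t/t_0)+O(\varepsilon^{-1}t_0^{3b}).$$
If $\langle s_0\rangle\le(\log t)^2$, this implies $Y\log t\le1+o(1)$, uniformly as $t\to\infty$. If $\langle s_0\rangle>(\log t)^2$, then $Y\le2Y_0=o(1/\log t)$.

The curve with $s_0=0$ stays in $\mathcal R_*$, because $|V|\lesssim\varepsilon t^{-1+b}$. Along it, $Y\log t\to1$. Now (2.5) follows from (4.8) and (4.9). ∎

### 4.4. Proof of Theorem 2.4

Suppose that such a solution exists. Under (4.2), its assumed decay implies (4.1), and Lemma 4.2 improves (4.2). Hence (4.7) and (4.10) hold for all time.

Choose $(s_0,\theta)$ with $\kappa G(s_0,\theta)<0$, and follow the integral curve of $\mathcal L$ from this point at time $t_0=\varepsilon^{-1}$. It stays in $\mathcal R_*$. Put
$$\widetilde Y(t)=Y(t)+\int_t^\infty|e|\,dt'.$$
The integral is $O(\varepsilon^{2-3b})$, so $\widetilde Y(t_0)<0$ by (4.10). Since $Y\le\widetilde Y$, we have
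$$\widetilde Y'\le-Y^2/t\le-\widetilde Y^2/t.$$
Thus $\widetilde Y\to-\infty$ in finite time, a contradiction. ∎

## 5. The proof in two dimensions

We write $f\lessapprox f'$ if $f\le C_1R^{C_2\eta}f'$. Here $C_1$ is an implicit constant as before, and $C_2$ is an **absolute** constant. Fix
$$\sigma=\tfrac1{200},\qquad\varsigma=\tfrac34\sigma.$$
We choose $\eta_0$ so that $C_2\eta_0\le\sigma/20$ for the finitely many constants $C_2$ that occur. We write $\theta=(\cos\vartheta,\sin\vartheta)$, and $\Omega$ denotes the rotation field.

### 5.1. The approximate solution

**Proposition 5.1 (The approximate solution and its characteristics).** *There are a smooth function $\phi_a$ and Lipschitz functions $u$ and $\mu>0$ with the following properties. We have $(\phi_a,u,\mu)=(\phi_L,s,1)$ unless $t\ge3$ and $|s|\le t/4$. Put*
$$\lambda=\langle u\rangle+\varepsilon R^{1/2},\qquad K=\varepsilon R^{-1/2}\lambda^{-1},\qquad\Lambda=\kappa\,\partial_r^2\phi_a,$$
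$$\mathcal L_a=L+V(\partial\phi_a)\partial_r,\qquad F_a=g^{\alpha\beta}(\partial\phi_a)\partial_\alpha\partial_\beta\phi_a.$$
*Then:*

**(a)** $\lambda^j|\partial^jZ^I\partial\phi_a|\lessapprox\varepsilon R^{-1/2}$ *and* $\lambda^j|\partial^jZ^IF_a|\lessapprox\varepsilon^2R^{-2}$.

**(b)** $\lambda\lesssim\mu\langle u\rangle\lessapprox\lambda\lesssim R$ *and* $\partial_ru\approx\mu^{-1}$.

**(c)** $\max(-\Lambda,0)+|\mathcal L_a\log\mu-\Lambda|+\langle u\rangle^{-1}|\mathcal L_au|\lessapprox\varepsilon R^{-3/2}$.

**(d)** $|\bar\partial\log\mu|+\langle u\rangle^{-1}|\bar\partial u|\lessapprox K$. *Also,* $|\partial_r^i\Omega^kf|\lessapprox f\lambda^{-i}$ *for* $f\in\{\mu,\langle u\rangle\}$ *and* $i,k\le1$.

**(e)** $|\partial^2\phi_a|\lesssim\varepsilon\langle t\rangle^{-1/2}(1+\varepsilon t^{1/2})^{-1}$, *and* $t\|\Lambda(t)\|_{L^\infty}\to\frac12$ *as* $t\to\infty$.

*Proof.* We first use $(t,u,\vartheta)$ as independent variables on $\{t\ge2,\ |u|\le t/2\}$, where we identify $R$ with $t$ up to constants. Subscripts denote partial derivatives in these variables.

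Let $M$ be a product of powers of $\varepsilon,t,\langle u\rangle,\lambda$. We write $f=\mathcal O(M)$ if $f$ is $\lessapprox M$ in absolute value, together with its repeated derivatives under $f\mapsto tf_t$, $f\mapsto\langle u\rangle f_u$ and $f\mapsto f_\vartheta$.

**Step 1: The linear solution.** Set $\Phi=\phi_L(t,(t+u)\theta)$ and $P=\Phi_u$. By Lemma 3.2 and (3.6),
$$\Phi=\mathcal O(\varepsilon t^{1/2}),\qquad P=\mathcal O(\varepsilon t^{-1/2}),$$
$$-\Phi_{tt}+2P_t+\frac P{t+u}+\frac{\Phi_{\vartheta\vartheta}}{(t+u)^2}=0.\tag{5.1}$$
Define
$$Q:=\kappa P-(\kappa-1)\Phi_t-2\kappa(tP)_t=\mathcal O(\varepsilon t^{-1/2}).$$
By (5.1),
$$Q=-(\kappa-1)\Phi_t-\kappa\Big\{\frac{uP}{t+u}+t\Phi_{tt}-\frac{t\Phi_{\vartheta\vartheta}}{(t+u)^2}\Big\}.$$
Since $\Phi_u=P$, this formula gives
$$Q_u=\mathcal O(\varepsilon t^{-3/2}).\tag{5.2}$$

**Step 2: The change of variables.** Put
$$\zeta(t,\vartheta)=\int_2^tQ(t',0,\vartheta)\,dt',\qquad X=2\kappa tP+\zeta,\qquad\mu=1+X_u=1+2\kappa tP_u.$$
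Then $X=\mathcal O(\varepsilon t^{1/2})$. By (5.2),
$$Q-\zeta_t=\mathcal O(\varepsilon\langle u\rangle t^{-3/2}).\tag{5.3}$$
By (3.9), (2.2) and the sign condition (2.3),
$$\mu\approx1+\varepsilon t^{1/2}\langle u\rangle^{-1+\eta},\qquad\kappa P_u\ge-C\varepsilon t^{-\frac32+\eta}.\tag{5.4}$$
Consequently,
$$\mu-1=\mathcal O(\varepsilon t^{1/2}/\langle u\rangle),\qquad\mu^{-1}=\mathcal O(\langle u\rangle/\lambda).$$

We relate $u$ to the physical variable $s=r-t$ by
$$s=u+X(t,u,\vartheta).$$
Since $\mu>0$, this is a diffeomorphism onto a region containing $\{t\ge2,\ |s|\le t/3\}$. The physical derivatives are
$$\partial_rf=f_u/\mu,\qquad Lf=f_t-X_t\partial_rf,\qquad\Omega f=f_\vartheta-X_\vartheta\partial_rf.\tag{5.5}$$
Thus $\partial_r$ maps $\mathcal O(M)$ to $\mathcal O(M/\lambda)$, while $tL$, $\Omega$ and $s\partial_r$ preserve $\mathcal O(M)$. It follows that
$$\partial^jZ^I\,\mathcal O(M)=\mathcal O(M\lambda^{-j}),\qquad\bar\partial\,\mathcal O(M)=\mathcal O(M/t).\tag{5.6}$$

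**Step 3: The deformed potential.** Define
$$\phi_{\rm in}:=\Phi+\kappa tP^2.$$
Since $ds=du+2\kappa P\,dt+2\kappa t\,dP+d\zeta$, we have the exact identity
$$d\phi_{\rm in}=P\,ds+(\Phi_t-\kappa P^2-P\zeta_t)\,dt+(\Phi_\vartheta-P\zeta_\vartheta)\,d\vartheta.$$
Hence $\partial_r\phi_{\rm in}=P$ and $\partial\phi_{\rm in}=\mathcal O(\varepsilon t^{-1/2})$. Applying (5.5) once more gives
$$L^2\phi_{\rm in}=\Phi_{tt}+\mathcal O(\varepsilon^2t^{-2}),\qquad\Omega^2\phi_{\rm in}=\Phi_{\vartheta\vartheta}+\mathcal O(\varepsilon^2),\qquad LP=P_t-X_t\partial_rP.$$
Insert these into (3.6), with $r=t+u+X$, and use (5.1). We obtain
$$\Box\phi_{\rm in}=-2X_t\partial_rP+\mathcal O(\varepsilon^2t^{-2}).$$
By (3.4), (5.3) and $\varepsilon t^{1/2}\lesssim\lambda$,
$$V(\partial\phi_{\rm in})=X_t+(Q-\zeta_t)+\mathcal O(\varepsilon^2t^{-1})=X_t+\mathcal O(\varepsilon\lambda t^{-3/2}).\tag{5.7}$$
Using (3.3), (5.6) and $\partial_rP=\mathcal O(\varepsilon t^{-1/2}/\lambda)$, we conclude that
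$$g^{\alpha\beta}(\partial\phi_{\rm in})\partial_\alpha\partial_\beta\phi_{\rm in}=2\big(V(\partial\phi_{\rm in})-X_t\big)\partial_rP+\mathcal O(\varepsilon^2t^{-2})=\mathcal O(\varepsilon^2t^{-2}).$$

This proves (a) for $\phi_{\rm in}$. Parts (b) and (d) follow from (5.4)–(5.6).

For (c), equations (5.5) and (5.7) give
$$\mathcal L_af=f_t+\mathcal O(\varepsilon\lambda t^{-3/2})\,\partial_rf.$$
The definition of $Q$ and (5.2) give $\mu_t=\kappa P_u+\mathcal O(\varepsilon t^{-3/2})$. Since $\Lambda=\kappa P_u/\mu$, part (c) follows from these identities and (5.4).

For (e), note that
$$2t\Lambda=1-\mu^{-1},\qquad|P_u|\lesssim\varepsilon t^{-1/2},\qquad\bar\partial\partial\phi_{\rm in}=\mathcal O(\varepsilon t^{-3/2}).$$
Also, $\mu\ge1-o(1)$ uniformly as $t\to\infty$, and $\mu\to\infty$ along $u=0$.

**Step 4: Gluing.** Let $\chi=\chi_1(t)\chi_2(s/t)$ be a smooth cutoff supported in $\{t\ge3,\ |s|\le t/4\}$ and equal to $1$ on $\{t\ge4,\ |s|\le t/8\}$. The required global triple is
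$$\big(\phi_L+\chi(\phi_{\rm in}-\phi_L),\ \ s+\chi(u-s),\ \ 1+\chi(\mu-1)\big).$$
Where $\chi\ne1$, we have $\langle s\rangle\approx\lambda\approx R$. On the part of this set where $\chi\neq0$,
$$\phi_{\rm in}-\phi_L=\Phi(t,u,\vartheta)-\Phi(t,u+X,\vartheta)+\kappa tP^2=\mathcal O(\varepsilon^2),$$
$$u-s=\mathcal O(\varepsilon t^{1/2}),\qquad\mu-1=\mathcal O(\varepsilon t^{-1/2}).$$
There, every derivative gains a factor $R^{-1}$, up to the losses allowed by $\lessapprox$. With Lemma 3.2, this gives all the stated bounds where $\chi\ne1$. ∎

### 5.2. The weighted energy

In the rest of the section, $w=\phi-\phi_a$ and
$$\ell:=\mu\langle u\rangle^{1-\sigma}.$$
By Proposition 5.1(b),
$$\lambda^{1-\sigma}\lesssim\ell\lessapprox\lambda,\qquad\ell^2/\lambda\lessapprox R^{1-2\sigma}.\tag{5.8}$$
For $j+|I|\le6$, let
$$\Pi_{j,I}=\ell^jR^{-\varsigma(j+2|I|+1)}.$$
Summing over these indices, define
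$$W=\sum\Pi_{j,I}|\partial\partial^jZ^Iw|,\qquad\overline W=\sum\Pi_{j,I}|\bar\partial\partial^jZ^Iw|,\qquad\mathcal E(t)=\|W(t)\|_{L^2}.$$
We call $j+2|I|$ the *weight* of $\partial\partial^jZ^Iw$, and $j+|I|$ its *order*.

By (3.10), (3.1) and $\varsigma>2\eta$, we have $\mathcal E(0)\lesssim\varepsilon^2$. Our bootstrap assumption is
$$\mathcal E(t)\le\varepsilon^{3/2}.\tag{5.9}$$

**Lemma 5.2 (Weighted Sobolev inequality).** *If $j+|I|\le4$, then*
$$\ell^j|\partial\partial^jZ^Iw|\lessapprox R^{-9/20}\ell^{-1/2}\,\mathcal E.\tag{5.10}$$

*Proof.* The exponents in $\Pi_{j,I}$ satisfy $\varsigma(j+2|I|+1)\le13\varsigma<1/20$.

Suppose first that $t\le2$ or $|s|\ge t/4$, so that $\ell\lesssim\langle s\rangle\approx R$. Apply the scaled embedding $H^2\subset L^\infty$ on a ball whose radius is a small multiple of $R$, and use (3.1). This gives
$$R^j|\partial\partial^jZ^Iw|\lesssim R^{-1+\frac1{20}}\mathcal E,$$
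which implies (5.10).

In the remaining region, let $f=\partial\partial^jZ^Iw$ and $F=\ell^{2j+1}|f|^2$. The fundamental theorem of calculus in $r$ and $\vartheta$ gives
$$\sup_{|s|\le t/4}F\lesssim t^{-1}\sum_{k\le1}\int_{|s|\le t/2}\big(t^{-1}|\Omega^kF|+|\partial_r\Omega^kF|\big)\,dx.$$
By Proposition 5.1(d) and (5.8), the right side is
$$\lessapprox t^{-1}\sum_{i,k\le1}\|\ell^{j+i}\partial_r^i\Omega^kf\|_{L^2(|s|\le t/2)}^2\lesssim t^{-1+\frac1{10}}\mathcal E^2.\qquad∎$$

Set
$$\nu(t):=\langle t\rangle^{-1-\sigma/5}+\varepsilon^{3/2}\langle t\rangle^{-2/5}(1+\varepsilon t^{1/2})^{-7/5}.$$
Then
$$\int_0^\infty\nu\,dt\lesssim1+\varepsilon^{3/2-6/5}\lesssim1.$$
By (5.8)–(5.10), each of the following quantities is $\lesssim\nu$, even after multiplication by $R^{C_2\eta}$:
$$R^{-1-\sigma/4},\qquad\varepsilon^2R^{-1}\ell^{-1},\qquad\varepsilon R^{-\frac12-\varsigma}\ell^{-1},\qquad\ell^{j-1}|\partial\partial^jZ^Iw|\quad(j+|I|\le4).\tag{5.11}$$
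For the second and third, we used $\ell\gtrsim(\varepsilon R^{1/2})^{1-\sigma}$. In particular, $|\partial^2w|\lesssim\nu$.

### 5.3. The commuted equation

**Lemma 5.3 (Structure of the commuted equation).** *Let $\psi$ be a component of $\partial^jZ^Iw$, where $j+|I|\le6$. Then*
$$\Pi_{j,I}\big|\Box_g\psi+2(j+1)\Lambda\,\partial_r\psi\big|\lesssim R^{C_2\eta}\big(K\overline W+\varepsilon^2R^{-2-\varsigma}\big)+\nu W.\tag{5.12}$$

*Proof.* Apply $\partial^jZ^I$ to
$$\Box_gw+\big(H^{\alpha\beta}(\partial\phi)-H^{\alpha\beta}(\partial\phi_a)\big)\partial_\alpha\partial_\beta\phi_a=-F_a.$$
The contribution of $F_a$ is controlled by Proposition 5.1(a).

Apart from $\Box_g\psi$, every other term is a bounded coefficient times a product of at least two factors of the form $\partial\partial^{j_k}Z^{I_k}\phi_a$ or $\partial\partial^{j_k}Z^{I_k}w$. These products satisfy
$$\sum_kj_k=j+1,\qquad\sum_k|I_k|\le|I|.$$
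At least one factor contains $w$. Each $w$-factor has order at most $j+|I|$, and hence weight at most $j+2|I|$. By Taylor expansion of the coefficients, we may assume that products with exactly two factors have constant coefficients.

Distribute the power of $\ell$ as $\ell^j=\ell^{-1}\prod_k\ell^{j_k}$. A $\phi_a$-factor, multiplied by $\ell^{j_k}$, is $\lessapprox\varepsilon R^{-1/2}$. We estimate the $w$-factor of highest order using $W$. Any other $w$-factor has order at most $3$.

After multiplication by $\Pi_{j,I}$, the following products are $\lesssim\nu W$ by (5.11):

- those with at least two $w$-factors;
- those with at least two $\phi_a$-factors;
- bilinear products whose $w$-factor has weight less than $j+2|I|$, since these gain a factor $R^{-\varsigma}$.

It remains to treat bilinear products whose $w$-factor has weight exactly $j+2|I|$. Write $\psi=\partial_{\alpha_1}\cdots\partial_{\alpha_j}Z^Iw$, and let $\psi_k$ be this expression with $\partial_{\alpha_k}$ omitted. These products sum to
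$$\sum_{k=1}^jH_0^{\alpha\beta\gamma}\,\partial_{\alpha_k}\partial_\gamma\phi_a\,\partial_\alpha\partial_\beta\psi_k+H_0^{\alpha\beta\gamma}\,\partial_\gamma\psi\,\partial_\alpha\partial_\beta\phi_a.$$
By (3.3) and Proposition 5.1(a),
$$\partial_\alpha\partial_\beta\phi_a=n_\alpha n_\beta\partial_r^2\phi_a+O(\varepsilon R^{-\frac32+C_2\eta}),\qquad|\partial^2\phi_a|\lessapprox K.\tag{5.13}$$
Also by (3.3),
$$n_{\alpha_k}\partial_\alpha\partial_\beta\psi_k=n_\alpha n_\beta\partial_r\psi+O(|\bar\partial\partial\psi_k|).$$
By (3.4), each of the $j+1$ terms therefore equals $2\Lambda\partial_r\psi$, up to errors allowed in (5.12). ∎

### 5.4. The energy estimate

Let $\psi$ be as in Lemma 5.3, with current $J^\alpha=J^\alpha[\psi]$. Put $D=\partial_r\psi$, so that $\partial_t\psi=-D+L\psi$. We denote by $\mathrm{Err}$ any quantity with
$$|\mathrm{Err}|\lesssim R^{C_2\eta}K|\partial\psi||\bar\partial\psi|+\nu|\partial\psi|^2.$$

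**Step 1: The divergence of the current.** By (5.11) and (5.13),
$$\partial_\delta g^{\alpha\beta}=H_0^{\alpha\beta\gamma}n_\gamma n_\delta\,\partial_r^2\phi_a+O(\nu).$$
The last two terms of (3.7) thus equal $2\Lambda D^2-\Lambda D^2+\mathrm{Err}$. Hence
$$\partial_\alpha J^\alpha=-(2j+1)\Lambda D^2-\partial_t\psi\,\big(\Box_g\psi+2(j+1)\Lambda D\big)+\mathrm{Err}.\tag{5.14}$$

**Step 2: The derivatives of the weight.** Define
$$\Theta=e^{q(u)}\,\Pi_{j,I}^2,\qquad q(u)=\int_{-\infty}^u\langle y\rangle^{-1-\eta}\,dy.$$
The function $q$ is bounded. From the definition of $J^\alpha$,
$$J^\alpha n_\alpha=-\tfrac12|\bar\partial\psi|^2+V(\partial\phi)D^2+O\big(|H||\partial\psi||\bar\partial\psi|\big).$$
Both $J^0-D^2$ and the angular component of $J$ are $O(|\partial\psi||\bar\partial\psi|+|H||\partial\psi|^2)$.

Let $f$ be one of $q(u)$, $\log\mu$ and $\log\langle u\rangle$. By Proposition 5.1(b) and (d), we have $|\partial_rf|\lessapprox\lambda^{-1}$ and $|\bar\partial f|\lessapprox K$. Using (5.11) to absorb the contributions of $\partial w$ to $H$ and $V$, we obtain
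$$J^\alpha\partial_\alpha f=D^2\,\mathcal L_af-\tfrac12|\bar\partial\psi|^2\,\partial_rf+\mathrm{Err}.$$
We also have
$$J^\alpha\partial_\alpha R=2J^0+\theta_iJ^i\ge0,\qquad\partial_rq(u)\gtrsim R^{-2\eta}\lambda^{-1}.$$
Proposition 5.1(c) now gives, for some $c_1>0$,
$$J^\alpha\partial_\alpha\log\Theta\le2j\Lambda D^2-c_1R^{-2\eta}\lambda^{-1}|\bar\partial\psi|^2+Cj\,R^{C_2\eta}\lambda^{-1}|\bar\partial\psi|^2+\mathrm{Err}.\tag{5.15}$$

The terms containing $\Lambda D^2$ in (5.14) and (5.15) add up to $-\Lambda D^2$. By Proposition 5.1(c), this is at most $C\nu|\partial\psi|^2$. Thus the growth of the weight is cancelled by the Riccati terms.

The third term in (5.15) is present only if $j\ge1$. In that case, (3.1) allows us to exchange one derivative $\partial$ for one field $Z$. This preserves the order and raises the weight by one, so
$$\Pi_{j,I}|\bar\partial\psi|\lesssim\ell R^{-1+\varsigma}W.$$
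By (5.8),
$$\lambda^{-1}\Pi_{j,I}^2|\bar\partial\psi|^2\lessapprox R^{-1-2\sigma+2\varsigma}W^2=R^{-1-\sigma/2}W^2.$$
This term is therefore controlled by $\nu W^2$.

**Step 3: Summation.** Sum over all $\psi$ and use Lemma 5.3. For some $c_2>0$,
$$\sum\partial_\alpha(\Theta J^\alpha)\le-c_2R^{-2\eta}\lambda^{-1}\overline W^2+CR^{C_2\eta}\big(KW\overline W+\varepsilon^2R^{-2-\varsigma}W\big)+C\nu W^2.$$
Since $K^2\lambda=\varepsilon^2R^{-1}\lambda^{-1}\le\varepsilon R^{-3/2}$, Young's inequality absorbs the mixed term into the first and last terms.

Integrate over $[0,t]\times\mathbb R^2$, and use $\|R^{-2-\sigma/2}\|_{L^2}\lesssim\langle t\rangle^{-1-\sigma/2}$. We arrive at
$$\mathcal E(t)^2\lesssim\varepsilon^4+\int_0^t\Big(\nu\,\mathcal E^2+\varepsilon^2\langle t'\rangle^{-1-\sigma/2}\mathcal E\Big)\,dt'.$$
Gronwall's inequality gives
$$\mathcal E(t)\lesssim\varepsilon^2.\tag{5.16}$$

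### 5.5. Proof of Theorem 2.2 for $d=2$

For small $\varepsilon$, estimate (5.16) improves (5.9). By Lemma 5.2,
$$|\partial w|\lesssim\varepsilon^2\langle t\rangle^{-2/5},\qquad|\partial^2w|\lesssim\varepsilon^2\langle t\rangle^{-2/5}(1+\varepsilon t^{1/2})^{-7/5}.$$
Together with Proposition 5.1, these bounds show that $\partial\phi$ stays small and $\partial^2\phi$ stays bounded. Hence the solution is global.

The last bound is at most $C\varepsilon\langle t\rangle^{-1/2}(1+\varepsilon t^{1/2})^{-1}$. Thus Proposition 5.1(a) and (e) give (2.4).

Finally, for fixed $\varepsilon$ we have $\partial^2w=O(t^{-11/10})$. By (5.13),
$$\kappa\operatorname{div}v=\Lambda+o(1/t)$$
uniformly in $x$. Proposition 5.1(e) now gives (2.5). ∎
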